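\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}

\newcommand{\ts}{\vspace{\baselineskip}\noindent{\bf Proof.}$\;\;$}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\RR}{{\bf R}}
\newcommand{\CC}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\rmd}{{\rm d}}

\title[A finiteness theorem for Calabi-Yau threefolds]{A finiteness theorem for families of Calabi-Yau threefolds parametrised by ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Garbagnati and van Geemen determined the variation of Hodge structures of a family of Calabi-Yau threefolds whose Picard-Fuchs equation has order two. It has multiplication by $\QQ(\sqrt{-3})$ and is parametrised by a ball quotient. We prove that only finitely many imaginary quadratic fields arise in this way from maximal families of projective Calabi-Yau threefolds, provided the ball quotient has a cusp, which is automatic if $h^{2,1}\geq 2$. Hence the one parameter families whose Picard-Fuchs equation has order two and a logarithmic singularity give only finitely many rational variations of Hodge structures, up to base change. Without projectivity, every imaginary quadratic field occurs.
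\end{abstract}

\maketitle

Garbagnati and van Geemen \cite{GG} studied a family of Calabi-Yau threefolds $X_\lambda$ with $h^{2,1}=1$ which had been found by Rohde \cite{Ro}. They identified $H^3(X_\lambda,\QQ)$ with the first cohomology group of a genus two curve, compatibly with an action of $\QQ(\sqrt{-3})$. The Jacobian of this curve is isogenous to the square of an elliptic curve, and the periods of $X_\lambda$ are the solutions of
\begin{equation}\label{hyp}
\lambda(1-\lambda)y''\,+\,(1-2\lambda)y'\,-\,\tfrac{2}{9}\,y\;=\;0.
\end{equation}
The order is two, and not four, because the Hodge bundle $\cF^2$ is flat. This also rules out maximal unipotent monodromy.

Here we consider all maximal families with flat $\cF^2$. By general Hodge theory, each of them has multiplication by an imaginary quadratic field $K$ and is parametrised by a ball quotient. Hodge theory puts no restriction on $K$. Automorphisms of the threefolds give the fields $\QQ(\sqrt{-3})$ and $\QQ(\sqrt{-1})$, and no others (\cite{Ro}, \cite{Ga}). However, $K$ need not come from an automorphism. For one of their seven families of double octics with an operator of order two, Cynk and van Straten \cite{CvS} found the weight three newform of level $8$, which belongs to $\QQ(\sqrt{-2})$.

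Our main result, Theorem \ref{main}, is that only finitely many fields $K$ occur when the ball quotient has a cusp. This covers all families with $h^{2,1}\geq2$. For $h^{2,1}=1$ it shows that the description of the Hodge structures in \cite{GG}, including the equation (\ref{hyp}), holds for every such family, with $\QQ(\sqrt{-3})$ replaced by a field from a finite list. We assume nothing on the geometry of the threefolds. For threefolds with a fibration, the finiteness also follows from the boundedness theorem of \cite{EFGMS}. The case which we cannot treat is that of a family parametrised by a compact Shimura curve.

At a cusp the threefolds break into a chain of components which meet along K3 or abelian surfaces, and $K$ is determined by the N\'eron-Severi lattice of these surfaces. We bound its determinant. The bound, Theorem \ref{bound}, applies to any degeneration of this type, so it also gives a finiteness result for the K-points of Picard-Fuchs equations of order four. In section \ref{central} we use the polarisation to draw a concave path in the nef cone of the surface, and in section \ref{det} we derive the bound from the concavity. In section \ref{nonK} we construct non-K\"ahler families for every imaginary quadratic field.

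\section{Families with flat $\cF^2$}

\subsection{Conventions}
A Calabi-Yau threefold is a smooth complex projective threefold $X$ with trivial canonical bundle and $H^1(X,\cO_X)=0$. A family is a smooth projective morphism to a smooth connected quasi-projective variety $Z$ whose fibers $X_z$ are Calabi-Yau threefolds. It is maximal if $q:=h^{2,1}(X_z)\geq1$ and the Kodaira-Spencer map is everywhere surjective. In that case the holomorphic three form and its first derivatives span the subbundle $\cF^2$ with fibers $H^{3,0}\oplus H^{2,1}$. Thus, for $q=1$, the Picard-Fuchs equation has order two exactly when $\cF^2$ is flat.

\subsection{Degenerations}
A degeneration is a family over $C-\{0\}$, where $C$ is a smooth curve and $0\in C$. We allow finite base changes, so the monodromy around $0$ may be assumed unipotent. Let $N$ be its logarithm, let $H^3_{\lim}$ be the limit mixed Hodge structure (\cite{Sc}) and let $\Omega_0$ span the line $F^3H^3_{\lim}$.

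The degeneration has {\it type II} if $N\Omega_0\neq0$ and $N^2\Omega_0=0$. Following \cite{CvS}, we call it a {\it K-point} if moreover $N^2=0$ and $N$ has rank two. At a K-point, $\Gr^W_2H^3_{\lim}$ is a two dimensional polarised Hodge structure of type $(2,0)+(0,2)$. Its endomorphism algebra is an imaginary quadratic field, the field of the K-point.

The next proposition uses only standard Hodge theory, cf.\ \cite{Ro}, \cite{FL}.

\subsection{Proposition}\label{hodge}
Consider a maximal family with flat $\cF^2$.
\begin{enumerate}
\item An imaginary quadratic field $K$ acts on the local system of the $H^3(X_z,\QQ)$, with eigenspaces $\cF^2$ and $\overline{\cF^2}$.
\item Any degeneration with $N\neq0$ obtained from a curve in $Z$ is a K-point with field $K$. Such a degeneration exists if $q\geq2$.
\item If $q=1$ and such a degeneration exists, then over a finite cover of $Z$ there are elliptic curves $E_z$ and an isomorphism of variations of Hodge structures
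$$
H^3(X_z,\QQ)\,\cong\,T_K\otimes H^1(E_z,\QQ),
$$
where $T_K$ is the constant Hodge structure of type $(2,0)+(0,2)$ on $K$.
\end{enumerate}

\ts
(1) A polarised complex variation of Hodge structures on $Z$ is a direct sum of variations with irreducible monodromy, and an irreducible local system carries at most one such variation up to a shift (\cite{De}, 1.13). The summand of $\cF^2$ which contains the three form also contains its derivatives. So $\cF^2$ is irreducible, and it remains so on finite \'etale covers of $Z$.

It follows that $\cF^2$ has no non-zero flat symmetric bilinear form. For $q=1$ the isotropic lines of such a form would be flat on a double cover. For $q>1$ the form would identify $\cF^2$, which has Hodge numbers $(1,q)$, with its dual, which has Hodge numbers $(q,1)$. The cup product $Q$ identifies $\overline{\cF^2}$ with the dual of $\cF^2$. Hence the flat symmetric forms on $H^3(X_z,\CC)$ are the multiples of $Q(x,Jy)$, where $J=i$ on $\cF^2$ and $J=-i$ on $\overline{\cF^2}$. This line of forms is defined over $\QQ$. So a non-zero real multiple of $J$ is rational, and it generates $K$.

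(2) The field $K$ acts on $H^3_{\lim}$ and commutes with $N$. One eigenspace is the sum of the pieces $I^{3,j}$ and $I^{2,j}$ of Deligne's splitting, and the former span the line $\CC\Omega_0$. As $N$ has type $(-1,-1)$, it kills the $I^{2,j}$ and maps $\Omega_0$ into their sum. The other eigenspace is the complex conjugate. Thus we have a K-point if $N\neq0$, and $K$ acts on $\Gr^W_2H^3_{\lim}$.

The cup product defines a Hermitian form of signature $(1,q)$ on the $K$-vector space $H^3(X_z,\QQ)$. On a finite cover of $Z$ we get a period map to an arithmetic quotient of the ball $\BB_q$. This map is algebraic (\cite{Bo}), and it is dominant because the family is maximal. If $q\geq2$ the Hermitian form is isotropic, so the quotient has a cusp. Choose a punctured curve whose image tends to a cusp. Its local monodromy is infinite, since a holomorphic map from a punctured disc to the ball extends to a map from the disc to the ball.

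(3) The image of $N$ is an isotropic $K$-line. Hence $H^3(X_z,\QQ)=K\otimes V$ for a symplectic plane $V$ over $\QQ$, and the special unitary group is $SL(V)$. The determinants of the monodromy operators are units of $K$, so on a finite cover the monodromy lies in $SL(V)$. It preserves a lattice in $V$, and the lines $H^{3,0}(X_z)\subset\cF^2_z\cong V\otimes\CC$ define the elliptic curves $E_z$.
\qed

\medskip

The following theorem will be proved in sections \ref{central} and \ref{det}. It does not require maximality or the flatness of $\cF^2$.

\subsection{Theorem}\label{bound}
There is a constant $c$ with the following property. For every type II degeneration of Calabi-Yau threefolds there are a K3 or abelian surface $S$ and a primitive sublattice $L\subset NS(S)$, containing a class of positive square, such that $|\det L|\leq c$ and such that the Hodge structure $L^\perp\subset H^2(S,\QQ)$ embeds into $\Gr^W_2H^3_{\lim}$.

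\subsection{Theorem}\label{main}
There is a finite set $\mathcal K$ of imaginary quadratic fields such that:
\begin{enumerate}
\item The field of any K-point of any family of Calabi-Yau threefolds is in $\mathcal K$.
\item The field $K$ of any maximal family with flat $\cF^2$ and $h^{2,1}\geq2$ is in $\mathcal K$.
\item Consider a maximal family with $h^{2,1}=1$ whose Picard-Fuchs equation has order two and has a local monodromy of infinite order. After a generically finite base change,
$$
H^3(X_z,\QQ)\,\cong\,T_K\otimes H^1(E_{\lambda(z)},\QQ),\qquad
E_\lambda:\;y^2+3xy+\lambda y=x^3,
$$
for some $K\in\mathcal K$ and a non-constant function $\lambda$. For a suitable choice of the three form, the Picard-Fuchs equation is the pull-back of (\ref{hyp}).
\end{enumerate}

\ts
At a K-point $\Gr^W_2H^3_{\lim}$ has dimension two. So in Theorem \ref{bound} we have $L=NS(S)$, and $\Gr^W_2H^3_{\lim}\cong T_S\otimes\QQ$, where $T_S$ is the transcendental lattice. As $H^2(S,\ZZ)$ is unimodular, $\det T_S=|\det L|\leq c$. The field of the K-point is $\QQ(\sqrt{-\det T_S})$, which proves (1).

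The other statements now follow from Proposition \ref{hodge}. In (3) one chooses a point of order three on $E_z$ to obtain the equation $E_\lambda$. The periods of $E_\lambda$ are well known to satisfy the hypergeometric equation with parameters $(\frac13,\frac23;1)$, which is (\ref{hyp}).
\qed

\section{The central fiber}\label{central}

\subsection{A minimal model}\label{model}
We fix a type II degeneration. After a base change and after shrinking $C$, it extends to a projective morphism $\cX\rightarrow C$ such that $\cX$ is $\QQ$-factorial and terminal, $K_\cX\sim0$, the fiber $\cX_0=\sum V_i$ is reduced and the pair $(\cX,\cX_0)$ is dlt (\cite{Fu}, Theorem 1.1). Let $H$ be a relatively ample divisor on $\cX$.

The squared norm of a generator of the relative canonical bundle grows like $|\log|t||^n$, where $n$ is the dimension of the dual complex of $\cX_0$ (\cite{BJ}, \cite{NX}). By the norm estimates of \cite{Sc}, type II means that $n=1$. So the components of the $V_i\cap V_j$, the double surfaces, are pairwise disjoint, and there is at least one of them. Let $D_i$ be the union of those in $V_i$. By adjunction (\cite{Ko}, Chapter 4), $(V_i,D_i)$ is a pair $(W,D)$ of the following kind:
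$$
(W,D)\ \mbox{is plt},\qquad D\ \mbox{is reduced and $\QQ$-Cartier},\qquad K_W+D\sim0.\leqno{(*)}
$$
The discrepancies of such a pair are integers, so $W$ has canonical singularities. The different on $D$ is an integral divisor with coefficients less than one, so it is zero. Hence $W$ is smooth along $D$ outside a finite set, and each component of $D$ has Du Val singularities and trivial canonical bundle. Its minimal resolution is a K3 or abelian surface.

Outside a finite subset of $D_i$, also $\cX$ is smooth along $D_i$ and $\cX_0$ has normal crossings there. Indeed, consider the local index one cover of the divisor $V_i\subset\cX$ at a smooth point of $V_i$. The preimage of $V_i$ is normal, because $(\cX,V_i)$ is plt, and it is \'etale over $V_i$ in codimension one. By purity the cover is trivial, so $V_i$ is Cartier at that point.

\subsection{The components}\label{mmp}
Let $V$ be a small $\QQ$-factorialisation of one of the $V_i$. Write its boundary as $D=\Sigma+\Sigma'$, where $\Sigma$ is irreducible and $\Sigma'$ may be zero. Let $S$ be the minimal resolution of $\Sigma$. For a divisor $A$ on $V$ we denote by $A|_S\in NS(S)_\QQ$ its pull-back to $S$.

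The divisor $H-s\Sigma$ is nef for small $s\geq0$. We run the minimal model program for $K_V+\Sigma'\sim-\Sigma$ with scaling of $H$ (\cite{KM}, \cite{BCHM}), and we use the same letters for divisors and their transforms. This gives divisorial contractions and flips, followed by a Mori fiber space,
$$
V=W_0\dashrightarrow W_1\dashrightarrow\ldots\dashrightarrow W_r=W\stackrel{\pi}{\longrightarrow}B,
$$
and rational numbers $0=s_0<s_1\leq\ldots\leq s_{r+1}$. The divisor $H-s\Sigma$ is nef on $W_j$ for $s_j\leq s\leq s_{j+1}$. On the extremal ray of $W_j$ which is contracted, $\Sigma$ is positive and $H-s_{j+1}\Sigma$ is trivial. In particular $\Sigma$ is never contracted, and its minimal resolution is $S$ at each stage.

Each non-trivial fiber of a birational contraction in this sequence meets $\Sigma$. By the connectedness theorem (\cite{KM}, Theorem 5.48) it does not meet $\Sigma'$. So all steps are isomorphisms near $\Sigma'$, and all the pairs $(W_j,\Sigma+\Sigma')$ satisfy $(*)$. Let $\nu_j:=\Sigma|_S$, computed on $W_j$, and let $M:=20!$. We need three facts.
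\begin{itemize}
\item[(a)] $M\nu_j\in NS(S)$. Indeed, $\nu_j$ is the pull-back of a Weil divisor on $\Sigma$, and $M$ kills the discriminant group of any root lattice of rank at most $19$.
\item[(b)] $\nu_{j+1}-\nu_j$ is the class of an effective $\QQ$-divisor. Indeed, on a common resolution, the pull-back of $\Sigma$ from $W_{j+1}$ minus its pull-back from $W_j$ is effective and exceptional, by the negativity lemma. Restrict this divisor to the strict transform of $\Sigma$ and push it forward to $S$.
\item[(c)] In passing from $W_j$ to $W_{j+1}$, any class $A|_S$ changes by a multiple of $\nu_{j+1}-\nu_j$. Indeed, $A$ is the sum of a multiple of $\Sigma$ and a divisor which is trivial on the extremal ray.
\end{itemize}

Suppose that $\Sigma'\neq0$. On $W$ it is disjoint from the $\pi$-ample divisor $\Sigma$. So its components dominate $B$ and are $\pi$-ample as well. Thus the general fiber of $\pi$ is $\PP^1$, the surface $\Sigma'$ is irreducible, and both $\Sigma$ and $\Sigma'$ map birationally onto $B$. (This is a $\PP^1$-link in the sense of \cite{Ko}.) We use $B$ to identify the minimal resolution $S'$ of $\Sigma'$ with $S$. As $\pi$ has relative Picard number one and $\Sigma-\Sigma'$ is trivial on the fibers, we have on $W$:
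\begin{equation}\label{link}
A|_S-A|_{S'}\in\QQ\nu_r\ \mbox{ for all }A,\qquad
\Sigma'|_{S'}=-\nu_r,\qquad (H-s_{r+1}\Sigma)|_S=H|_{S'}.
\end{equation}

Suppose that $\Sigma'=0$. We then call $\pi:W\rightarrow B$ an {\it end}, and we define
$$
\nu\,:=\,\nu_r\,=\,-K_W|_S,\qquad P\,:=\,(\pi^*N^1(B)_\QQ)|_S.
$$
If $B$ is a surface, then $S\rightarrow B$ has degree two. The two form on $S$ is the residue of a three form with poles only along $\Sigma$. By the residue theorem on the fibers, the covering involution $\iota$ of $S$ changes its sign.

\subsection{A path in the nef cone}\label{path}
We have seen that each $V_i$ contains at most two double surfaces. The dual graph of $\cX_0$ is not a cycle, because its first cohomology group injects into $H^1(X_t,\QQ)=0$. So the components form a chain $V_0,\ldots,V_k$, with double surfaces $\Sigma_i=V_{i-1}\cap V_i$. We apply section \ref{mmp} to $V_0$ with $\Sigma=\Sigma_1$, and to $V_i$ with $\Sigma=\Sigma_i$ for $i\geq1$. This identifies the minimal resolutions of all the $\Sigma_i$ with one surface $S$. The components $V_0$ and $V_k$ give two ends, with data $(\nu^-,P^-)$ and $(\nu^+,P^+)$.

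Each component gives a continuous path $s\mapsto(H-s\Sigma)|_S$, computed on $W_j$ for $s_j\leq s\leq s_{j+1}$. We traverse the path of $V_0$ backwards, and then those of $V_1,\ldots,V_k$ forwards. Since $\cX_0\sim0$, the normal classes of $\Sigma_i$ in $V_{i-1}$ and in $V_i$ are opposite. Together with (\ref{link}), this shows that the values and the slopes of consecutive paths agree at the junctions.

The result is a continuous piecewise linear map
$$
h\,:\;[0,\ell]\,\longrightarrow\,{\rm Nef}(S),\qquad h(0)\in P^-,\quad h(\ell)\in P^+.
$$
There are numbers $0=x_0\leq x_1\leq\ldots\leq x_{m+1}=\ell$, not necessarily distinct, and classes $v_0,\ldots,v_m\in M^{-1}NS(S)$ such that $h$ has slope $v_a$ on $[x_a,x_{a+1}]$ and
$$
v_0=\nu^-,\qquad v_m=-\nu^+,\qquad G_a:=v_{a-1}-v_a\ \mbox{ is $\QQ$-effective}.
$$
So $x\mapsto u\cdot h(x)$ is concave for any nef class $u$. Taking the infimum over the nef $u$ with $u^2=1$, we see that $\sqrt{h(x)^2}$ is concave. At the junction given by $\Sigma_i$, the class $h(x)$ is the pull-back of an ample class on $\Sigma_i$. Therefore $h(x)^2>0$ for $0<x<\ell$.

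\subsection{Proposition}\label{coh}
Let $U\subset NS(S)_\QQ$ be a subspace which contains $P^-$, $P^+$, the slopes $v_a$ and the exceptional curves of all the maps $S\rightarrow\Sigma_i$. Then the Hodge structure $U^\perp\subset H^2(S,\QQ)$ embeds into $\Gr^W_2H^3_{\lim}$.

\ts
Let $\cY\rightarrow\cX$ be a projective log resolution which is an isomorphism over the simple normal crossing locus of $(\cX,\cX_0)$. We restrict it to a small disc around $0$. Let $Y=\bigcup Y_j$ be the reduced central fiber, where $Y_0,\ldots,Y_k$ are the strict transforms of $V_0,\ldots,V_k$.

The kernel of $H^3(Y)=H^3(\cY)\rightarrow H^3(\cY-Y)$ is a quotient of $H_5(Y)(-4)$, which has weights $\geq3$. By the Wang sequence, the kernel of $H^3(\cY-Y)\rightarrow H^3_{\lim}$ is a quotient of $H^2_{\lim}(-1)$, which has weight $4$ since $h^{2,0}(X_t)=0$ (cf.\ \cite{PS}, Chapter 11). So $\Gr^W_2H^3(Y)$ injects into $\Gr^W_2H^3_{\lim}$. The former is the middle cohomology of the complex
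$$
\bigoplus H^2(Y_i)\,\longrightarrow\,\bigoplus H^2(Y_i\cap Y_j)\,\longrightarrow\,\bigoplus H^2(Y_i\cap Y_j\cap Y_l).
$$

Let $S_i\subset Y_{i-1}\cap Y_i$ be the strict transform of $\Sigma_i$. It maps birationally onto $S$. By section \ref{model}, the triple curves on $S_i$ lie over points of $\Sigma_i$. So the pull-back to $S_1$ of a class $\gamma\in U^\perp$, extended by zero on the other surfaces, is a cocycle. This defines a morphism of Hodge structures $U^\perp\rightarrow\Gr^W_2H^3(Y)$. Suppose that the cocycle of $\gamma$ is the coboundary of $(\alpha_j)$. Pushing forward from the $S_i$ to $S$ and adding up, we get
\begin{equation}\label{sum}
\pm\gamma\,=\,\alpha_0|_{S_1}\,+\,\sum_{i=1}^{k-1}\left(\alpha_i|_{S_{i+1}}-\alpha_i|_{S_i}\right)\,-\,\alpha_k|_{S_k}.
\end{equation}

The Hodge structure $U^\perp$ is the sum of the irreducible Hodge structure $T_S\otimes\QQ$ and a space of divisor classes. So it suffices to show that $\gamma=0$ when $\gamma$ is a holomorphic two form or a divisor class.

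In the first case we may take the $\alpha_j$ to be holomorphic two forms. The fibers of the Mori fiber spaces are rationally connected, so $\alpha_0,\ldots,\alpha_k$ come from resolutions of the bases. Thus the terms in the sum over $i$ vanish. Each of the two outer terms is either zero for dimension reasons or is an $\iota$-invariant two form, which is again zero.

In the second case we may take the $\alpha_j$ to be $\QQ$-divisors. Modulo the exceptional curves of the maps $S\rightarrow\Sigma_i$, the terms of (\ref{sum}) can be computed on the $\QQ$-factorialisations of the $V_i$. By fact (c) and (\ref{link}) they all lie in $U$. As $U$ contains a class of positive square, $U\cap U^\perp=0$ and so $\gamma=0$.
\qed

\section{The bound on the determinant}\label{det}

In this section `bounded' means bounded by a constant which does not depend on the degeneration. By \cite{KMMT} there is a constant $c_0\geq1$ such that $(-K_W)^3\leq c_0$ for any projective threefold $W$ with canonical singularities and $-K_W$ ample. Passing to the anticanonical model, the same holds if $-K_W$ is nef and big. We fix
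$$
\epsilon\,:=\,1/(M\sqrt{c_0}).
$$

\subsection{Norms}\label{norms}
A unit vector is a class $u$ in the positive cone of $NS(S)_\RR$ with $u^2=1$. The unit vectors form a hyperbolic space, and the distance between $u$ and $u'$ is ${\rm arcosh}(u\cdot u')$. Each of them defines a Euclidean norm
$$
\|e\|_u^2\,:=\,2(e\cdot u)^2-e^2.
$$
One has $|e\cdot e'|\leq\|e\|_u\|e'\|_u$ and $\|e\|_{u'}\leq2(u\cdot u')\|e\|_u$.

For a subspace $U\subset NS(S)_\QQ$ which contains a class of positive square, let $\delta(U):=|\det(U\cap NS(S))|$. As $\dim U\leq20$, the number $\delta(U)$ is bounded if $U$ is spanned by integral classes of bounded $u$-norm for a single $u$. If $u\in U_\RR$ and $e\notin U$ is integral, then projecting $e$ to $U^\perp$ shows that
\begin{equation}\label{step}
\delta(U+\QQ e)\,\leq\,\|e\|_u^2\;\delta(U).
\end{equation}

\subsection{Thick and thin classes}\label{thick}
A {\it fiber class} is a primitive nef class $F\in NS(S)$ with $F^2=0$. It is the class of the fibers of a genus one fibration on $S$. A nef and big class $b\in NS(S)_\RR$ is {\it $F$-thin} if $b\cdot F<\epsilon\sqrt{b^2}$, and it is {\it thick} if it is not $F$-thin for any $F$. Let $\cU$ be the set of thick unit vectors.

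Up to sign, any isotropic integral class becomes nef after reflections in $(-2)$-curves, and these reflections do not increase its degree on a nef class. Hence
\begin{equation}\label{min}
\|e\|_u\,\geq\,\epsilon\qquad\mbox{for all }u\in\cU,\ 0\neq e\in NS(S).
\end{equation}
For distinct fiber classes and a unit vector $u$ we have $1\leq F\cdot F'\leq2(u\cdot F)(u\cdot F')$. So a class is $F$-thin for at most one $F$, and a nef unit vector with $u\cdot F=\epsilon$ is thick.

Fix a fiber class $F$. For classes $a,b$ of positive degree on $F$ we define
$$
\tau(a):=\frac{a^2}{2\,a\cdot F},\qquad
\Delta(a,b):=-\frac12\left(\frac{a}{a\cdot F}-\frac{b}{b\cdot F}\right)^2.
$$
Then $\Delta(a,b)\geq0$ by the Hodge index theorem, and $\Delta$ does not change if multiples of $F$ are added to $a$ or $b$. Expanding the square gives
\begin{equation}\label{prod}
a\cdot b\,=\,(b\cdot F)\,\tau(a)\,+\,(a\cdot F)\,\tau(b)\,+\,(a\cdot F)(b\cdot F)\,\Delta(a,b).
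\end{equation}
An irreducible curve which is not in a fiber has $\tau\geq-1$. Therefore:
\begin{equation}\label{hor}
\mbox{if $\tau(a)>a\cdot F$, then $a$ is positive on all curves which are not in a fiber.}
\end{equation}

Let $p_F(a)$ be the unique unit vector in the plane $\RR a+\RR F$ which has degree $\epsilon$ on $F$. It has $\tau=1/(2\epsilon)$. If $a$ is non-negative on the components of the fibers, then $p_F(a)$ is nef by (\ref{hor}), and so $p_F(a)\in\cU$.

For a nef class $b$ we define
$$
\psi(b)\,:=\,\inf_{u\in\cU}\,u\cdot b.
$$
If $b$ is big, the infimum is attained at
$$
u(b)\,:=\,b/\sqrt{b^2}\quad\mbox{if $b$ is thick},\qquad
u(b)\,:=\,p_F(b)\quad\mbox{if $b$ is $F$-thin}.
$$
In the first case this holds because $u\cdot u'\geq1$ for unit vectors. In the second case $b=\epsilon^{-1}(b\cdot F)\,p_F(b)+\beta F$ with $\beta>0$, and $p_F(b)$ minimises the degree on both summands. This also shows that $b\cdot F<\epsilon\,\psi(b)$ if $b$ is $F$-thin. The map $b\mapsto u(b)$ is continuous.

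\subsection{Lemma}\label{ends}
There is a constant $c_1$ with the following property. Let $\pi:W\rightarrow B$ be an end and let $b\in P$ be nef. Then there is a $u_0\in\cU$ such that
\begin{enumerate}
\item $u_0\cdot b=\psi(b)$ and $u_0\cdot\nu\leq c_1$,
\item $P$ lies in the span of the integral classes $e$ with $\|e\|_{u_0}\leq c_1$.
\end{enumerate}
Moreover, if $b$ is $F$-thin or is a positive multiple of a fiber class $F$, then $\nu\cdot F\leq9$.

\ts
If $B$ is a point, then $P=0$, the class $\nu$ is nef and big, and $\nu^2=(-K_W)^3\leq c_0$. As $\nu\cdot F\geq1/M$ for each fiber class, $\nu$ is thick. We take $u_0=u(\nu)$.

Let $B$ be a curve. The general fiber of $\pi$ is a Del Pezzo surface with Du Val singularities, on which $\Sigma$ cuts out an anticanonical curve. So $S\rightarrow B$ is a genus one fibration, its fiber class $F$ spans $P$, and $1\leq\nu\cdot F\leq9$. The class $\nu$ is non-negative on the components of the fibers. If $\tau(\nu)>9$, then $\nu$ is nef and big by (\ref{hor}). In that case $-K_W\sim\Sigma$ is nef and big, and so $\nu^2\leq c_0$. Thus $\tau(\nu)$ is bounded from above in any case. We take $u_0=p_F(\nu)$. It has the smallest possible degree $\epsilon$ on $F$, and $u_0\cdot\nu=\epsilon\tau(\nu)+\nu\cdot F/(2\epsilon)$.

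Finally let $B$ be a surface. The fixed locus $R$ of $\iota$ is a smooth curve, possibly empty or disconnected, and $R^2=-\chi_{top}(R)\geq-24$ by the Lefschetz formula. The Stein factorisation of $S\rightarrow B$ shows that $P$ consists of the $\iota$-invariant classes which are orthogonal to the curves contracted over $B$. We claim that
\begin{equation}\label{conic}
\nu\cdot a\,\leq\,2R\cdot a\qquad\mbox{for all nef }a\in P_\RR.
\end{equation}
We may assume that $a$ is the pull-back of a general very ample curve $\Gamma\subset B$, of genus $g$. The surface $W_\Gamma=\pi^{-1}(\Gamma)$ is ruled over $\Gamma$ and has Du Val singularities, so $K_{W_\Gamma}^2\leq8(1-g)$. It meets $\Sigma$ in a smooth double cover $\Gamma'$ of $\Gamma$, of genus $g'$, which lies in the smooth locus of $W_\Gamma$. By adjunction $K_{W_\Gamma}+\Gamma'$ is numerically a multiple of the fiber, and restricting to $\Gamma'$ shows that the multiple is $g'-1$. Hence
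$$
\nu\cdot a\,=\,(\Gamma')^2\,=\,K_{W_\Gamma}^2+4(g'-1)\,\leq\,8(1-g)+4(g'-1)\,\leq\,2R\cdot a,
$$
where the last step is the Riemann-Hurwitz formula. This proves (\ref{conic}).

If $a\in P$ is $F$-thin, then $F$ is $\iota$-invariant by its uniqueness. The curves contracted over $B$ are orthogonal to $a$, so they lie in fibers by (\ref{hor}). Thus $F\in P$. It follows that $u(a)\in P_\RR$ for all nef and big $a\in P$. For any fiber class $F$ we have $R\cdot F\leq4$, because $\iota$ has at most four fixed points on a fiber if it preserves the fibration, which is the case when $F\in P$; only this case is needed. So (\ref{conic}) gives the last assertion of the lemma.

Let $a\in P$ be nef and big. We take $u_0=u(b)$ if $b$ is big, $u_0=u(a)$ if $b=0$, and $u_0=p_F(a)$ if $b$ is a positive multiple of $F$. Then $u_0\in\cU\cap P_\RR$ and $u_0\cdot b=\psi(b)$.

The lattice $\Lambda:=H^2(S,\ZZ)^\iota$ lies in $NS(S)$ and its determinant divides $2^{22}$. As $u_0\in\Lambda_\RR$, the form $\|\cdot\|_{u_0}^2$ on $\Lambda$ has the same determinant, up to sign. By (\ref{min}) and Minkowski's theorem, $\Lambda$ has a basis of bounded $u_0$-norm. This proves (2).

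By (\ref{conic}) it remains to bound $R\cdot u_0$. Rounding a large, but bounded, multiple of $u_0$ gives a class $A\in\Lambda$ in the positive cone with $A\cdot u_0$ bounded. We replace $A$ by the unique nef class in its orbit under the Weyl group. By uniqueness it is still $\iota$-invariant, and $A\cdot u_0$ has not increased. Now $1\leq A^2\leq(A\cdot u_0)^2$, so $A^2$ is bounded and $u_1:=A/\sqrt{A^2}$ is at bounded distance from $u_0$.

Let $\mathcal A$ be a line bundle with class $A$. The involution acts on $\mathcal A\otimes\iota^*\mathcal A$, trivially on the fibers over $R$, and this bundle has no higher cohomology. By the holomorphic Lefschetz formula, the trace of $\iota$ on its sections is $A\cdot R$. Hence $0\leq A\cdot R\leq2A^2+2$. As $R^2\geq-24$, the norm $\|R\|_{u_1}$ is bounded, and then so is $\|R\|_{u_0}$.
\qed

\subsection{A concave function}\label{concave}
We return to the path $h$ of section \ref{path}. Let $u^-,u^+\in\cU$ be the vectors given by Lemma \ref{ends} for the two ends, with $b=h(0)$ and $b=h(\ell)$ respectively. We define
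$$
\varphi(x)\,:=\,\psi(h(x))\quad(0\leq x\leq\ell),\qquad
u_x\,:=\,u(h(x))\quad(0<x<\ell).
$$
The function $\varphi$ is an infimum of concave functions, so it is concave. Its one-sided derivatives on $(0,\ell)$ are $u_x\cdot h'(x\pm)$.

Let $v:=h'(0+)=\nu^--\sum_{x_a=0}G_a$. We have $\varphi(x)\leq u^-\cdot h(x)$, with equality for $x=0$. Hence $\varphi'\leq u^-\cdot v\leq u^-\cdot\nu^-\leq c_1$. In the same way the other end gives $\varphi'\geq-c_1$. So
\begin{equation}\label{slope}
-c_1\,\leq\,\varphi'(x\pm)\,\leq\,u^-\cdot v\,\leq\,c_1,\qquad
u^-\cdot G_a\leq2c_1\quad\mbox{if }x_a=0,
\end{equation}
and similarly $u^+\cdot G_a\leq2c_1$ if $x_a=\ell$.

We claim that $u_x$ has a limit for $x\rightarrow0$, and that this limit is at bounded distance from $u^-$. There are three cases.
\begin{itemize}
\item If $h(0)$ is big, the limit is $u^-$.
\item If $h(0)=0$, then $v$ is nef, $v^2\geq M^{-2}$ and $u_x=u(v)$ for small $x$. Since $u(v)\cdot v\leq u^-\cdot v\leq c_1$, both $u(v)$ and $u^-$ are at bounded distance from $v/\sqrt{v^2}$.
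\item If $h(0)$ is a positive multiple of a fiber class $F$, then $v\cdot F\geq1/M$. For small $x$ the class $h(x)$ is $F$-thin and $u_x=p_F(v)$. Both $u^-$ and $p_F(v)$ have degree $\epsilon$ on $F$. So (\ref{prod}) and (\ref{slope}) give
$$
\epsilon\,(v\cdot F)\,\Delta(u^-,v)\,=\,u^-\cdot v-p_F(v)\cdot v\,\leq\,2c_1,
$$
and thus $u^-\cdot p_F(v)=1+\epsilon^2\Delta(u^-,v)$ is bounded.
\end{itemize}
The same holds at $\ell$. So $x\mapsto u_x$ extends to a continuous, piecewise smooth path on $[0,\ell]$. Only finitely many fiber classes have degree $\epsilon$ on a point of this path. Hence the $x\in(0,\ell)$ for which $h(x)$ is thin form finitely many open intervals, each with its own fiber class. We call these the thin intervals.

Let $w(x)$ be the component of $h'(x)$ orthogonal to $h(x)$ if $h(x)$ is thick, and orthogonal to the plane $\RR h(x)+\RR F$ if $h(x)$ is $F$-thin. We put $|w|=\sqrt{-w^2}$. Outside a finite set, the derivative of $u_x$ is $w/\sqrt{h^2}$ in the first case and $\epsilon w/(h\cdot F)$ in the second case. So $\varphi''\,\rmd x=-|w|\,\rmd s$ there, where $\rmd s$ is the hyperbolic arc length along the path $u_x$. Adding the jumps of $\varphi'$ and using (\ref{slope}), we obtain the main estimate:
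\begin{equation}\label{energy}
\sum_{0<x_a<\ell}u_{x_a}\cdot G_a\;+\;\int_0^\ell|w|\,\rmd s\;\leq\;2c_1.
\end{equation}

We also need that, outside a finite set,
\begin{equation}\label{size}
\|h'(x)\|_{u_x}\,\leq\,|w(x)|+c_2
\end{equation}
for a constant $c_2$. Since $u_x\cdot h'(x)=\varphi'(x)$ is bounded, this is clear if $h(x)$ is thick. On a thin interval $(\alpha,\beta)$ we have $u_x\cdot F=\epsilon$, so it suffices to bound the derivative of the concave function $f(x)=h(x)\cdot F$. If $\alpha=0$ and $h(0)$ is $F$-thin or a positive multiple of $F$, then $f'(\alpha+)\leq\nu^-\cdot F\leq9$. Otherwise $f(\alpha)=\epsilon\varphi(\alpha)$, whereas $f<\epsilon\varphi$ on $(\alpha,\beta)$, and so $f'(\alpha+)\leq\epsilon c_1$. The same argument at $\beta$ bounds $f'$ from below.

\subsection{Proof of Theorem \ref{bound}}
We attach finitely many integral classes to points $x\in[0,\ell]$, in such a way that a class attached to $x$ has bounded $u_x$-norm.
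\begin{itemize}
\item To $0$ and to $\ell$ we attach the classes from Lemma \ref{ends}(2). Their spans contain $P^-$ and $P^+$ respectively.
\item To the left end point of a thin interval we attach its fiber class.
\item The negative part of the Zariski decomposition of the integral class $MG_a$ is supported on a root system of $(-2)$-curves. So $M^2G_a=A+\sum n_iC_i$, where $A$ is integral and nef, the $C_i$ are $(-2)$-curves and the $n_i$ are positive integers. We attach $A$ and the $C_i$ to $x_a$. Their degrees on $u_{x_a}$, or on $u^\pm$ if $x_a$ is an end point, are bounded by (\ref{energy}) and (\ref{slope}). As their squares are at least $-2$, their norms are bounded.
\end{itemize}

Let $y\in[0,\ell]$ be the largest number such that the path $u_x$, $0\leq x\leq y$, has length at most one. The norms defined by the points of this part of the path differ by bounded factors. Let $U_1$ be the span of the classes attached to points of $[0,y]$. It contains $h(0)$ and the $G_a$ with $x_a\leq y$.

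If $y=\ell$, then $U_1$ also contains $h(\ell)$. The relation
$$
h(\ell)-h(0)\,=\,\ell v_0-\sum_a(\ell-x_a)G_a
$$
shows that it contains $v_0$. If $y<\ell$, then the length is exactly one. By (\ref{energy}) and (\ref{size}) there is an $x<y$ for which the integral class $Mh'(x)$ has bounded $u_x$-norm. We add this class to $U_1$, and then again $v_0\in U_1$. In both cases $h([0,y])\subset(U_1)_\RR$, and $U_1$ is spanned by integral classes of bounded $u_y$-norm. So $\delta(U_1)$ is bounded.

Now we add the classes attached to the points $x>y$, one at a time and in increasing order of $x$. When we reach $x$, the space constructed so far contains $h(0)$, $v_0$ and the $G_a$ with $x_a<x$. It also contains the fiber classes of the thin intervals which start before $x$. So its real span contains $u_{x'}$ for all $x'<x$, and by continuity it contains $u_x$. By (\ref{step}), each class which increases the dimension multiplies $\delta$ by a bounded factor. This happens fewer than $20$ times.

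Finally we add the exceptional curves of the maps $S\rightarrow\Sigma_i$. Each of these is a $(-2)$-curve orthogonal to one of the big classes $h(x)$, so by (\ref{step}) it multiplies $\delta$ by at most two if it increases the dimension.

We obtain a space $U$ with bounded $\delta(U)$ to which Proposition \ref{coh} applies. The theorem follows, with $L=U\cap NS(S)$.
\qed

\section{Non-K\"ahler threefolds}\label{nonK}

The path $h$ came from the polarisation, and Theorem \ref{main} is false without one. To see this we modify the dihedral quotients of the product of a K3 surface and an elliptic curve (cf.\ \cite{HK}), using an infinite dihedral group. The idea of obtaining unbounded non-K\"ahler threefolds from automorphisms of infinite order of K3 surfaces is due to Hashimoto and Sano \cite{HS}.

\subsection{Proposition}\label{all}
Let $K$ be any imaginary quadratic field. There are compact complex threefolds $X_\mu$, for $0<|\mu|<1$, with trivial canonical bundle and $H^1(\cO_{X_\mu})=0$, which form the Kuranishi family of each of them, such that
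$$
H^3(X_\mu,\QQ)\,\cong\,T_K\otimes H^1(\CC^*/\mu^\ZZ,\QQ).
$$
The holomorphic three form spans $T_K^{2,0}\otimes H^{1,0}$, so the Picard-Fuchs equation has order two.

\ts
Write $K=\QQ(\sqrt{-n})$ with an integer $n>2^{16}$. The K3 lattice has the orthogonal primitive sublattices
$$
\Lambda_+\,=\,U\oplus E_8\oplus D_8\oplus A_1,\qquad
\Lambda_-\,=\,\langle2\rangle\oplus\langle2\rangle\oplus\langle-2\rangle,
$$
where $U$ now denotes the hyperbolic plane. They are the eigenlattices of an involution. Choose a primitive $e\in\Lambda_-$ with $e^2=-2n$, for example $e=(a,b,a+1)$ with $2a+1-b^2=n$. Its orthogonal complement $T$ in $\Lambda_-$ is positive definite of determinant $4n$. Let $S$ be a K3 surface with transcendental lattice $T$, so that $T\otimes\QQ\cong T_K$.

No $(-2)$-class of $S$ is orthogonal to $\Lambda_+$. After changing the marking by the Weyl group, we may assume that $\Lambda_+$ contains an ample class and that an isotropic generator $F$ of $U$ is nef. By the Torelli theorem the involution is induced by an automorphism $\iota$ of $S$. Its fixed locus consists of nine rational curves (\cite{Ni}).

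The class $F$ defines an elliptic fibration with a section. The lattice $F^\perp/\ZZ F$, taken in $NS(S)$, has determinant $4n>2^{18}$. So its roots do not have rank $18$, and they span the same space as $E_8\oplus D_8\oplus A_1$. Thus the Mordell-Weil group has rank one, and it corresponds to the class $e$. The translation $g$ by a section of infinite order maps $e$ to $e+rF$ with $r\neq0$. Let $\iota'=g\iota g^{-1}$. Then the classes on which both $\iota$ and $\iota'$ act as $-1$ are exactly those in $T$. The automorphism $\sigma=\iota\iota'$ preserves the two form $\omega$ and the class $F$. So its eigenvalues on $H^2(S,\CC)$ have absolute value one.

Let $Y$ be the quotient of $S\times\CC^*$ by $(p,z)\mapsto(\sigma p,\mu z)$. It is a flat bundle over $E=\CC^*/\mu^\ZZ$ with fiber $S$. The map $(p,z)\mapsto(\iota p,1/z)$ induces an involution $j$ of $Y$ which preserves $\omega\wedge\rmd z/z$. On each of the four fibers which it preserves, $j$ acts as a conjugate of $\iota$. So its fixed locus consists of rational curves. We blow these up and define $X_\mu$ to be the quotient by $j$. It has trivial canonical bundle and $H^1(\cO_{X_\mu})=H^1(E,\cO_E)^j=0$. The blow-up formulas (see \cite{RYY} for Dolbeault cohomology) give
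$$
H^3(X_\mu,\QQ)=H^3(Y,\QQ)^j,\qquad H^1(X_\mu,\Omega^2)=H^1(Y,\Omega^2)^j.
$$

The space $H^3(Y,\QQ)$ is the first cohomology group of $E$ with coefficients in the local system $H^2(S,\QQ)$. It is the sum of the invariants and the coinvariants of $\sigma$, and $j$ acts on both as $-\iota$. Hence $H^3(X_\mu,\QQ)=T\otimes H^1(E,\QQ)$.

Next we have $\Omega^2_Y\cong\Theta_Y=\Theta_{Y/E}\oplus\cO_Y$, where $\Theta$ denotes the tangent sheaf. The space $H^1(Y,\Theta_{Y/E})$ consists of the holomorphic maps $f:\CC^*\rightarrow H^1(S,\Theta_S)$ with $f(\mu z)=\sigma_*f(z)$. The Laurent expansion shows that $f$ is constant. A $j$-invariant $f$ thus corresponds to a $(1,1)$-class in $T\otimes\CC$, so it is zero. Since $H^1(Y,\cO_Y)\cong\CC$, we get $\dim H^1(X_\mu,\Theta)\leq1$. The periods of $E$ show that the Kodaira-Spencer class of the family is nowhere zero. So it is the Kuranishi family.
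\qed

\subsection{Remarks}
The constant in Theorem \ref{bound} can be computed from $c_0$, but it is very large, and we do not determine the set $\mathcal K$.

In the picture of Mirror Symmetry proposed in \cite{DHT}, a degeneration into two components meeting along a K3 surface corresponds to a K3 fibration on the mirror threefold. Theorem \ref{bound} can thus be seen as a mirror of the boundedness of such fibrations proved in \cite{EFGMS}.

One would like to remove the condition on the local monodromy in Theorem \ref{main}(3). By the proof of Proposition \ref{hodge}, it fails only if the period map dominates a compact Shimura curve. Our method says nothing about this case, and we do not know whether it occurs for projective Calabi-Yau threefolds.

\end{document}
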